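# Constructive Design and Minimax Estimation under Network Interference with Many Invalid Instruments

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a network experiment, treating one unit can change the outcomes of its neighbors. A standard model takes each of $n$ outcomes to be a polynomial of degree $\beta$ in the treatments of at most $d$ units. How accurately the total treatment effect can be estimated, when both the design and the estimator may be chosen, has been an open problem. For possibly random potential outcomes with bounded second moments and all $2\le\beta\le d\le n$, we show that the minimax mean squared error on the worst network is, up to universal constants,
$$\min\{1,\ d^2/n,\ \beta d^{3/2}/n,\ \beta\sqrt{d/n}\}.$$
For fixed $\beta$, this improves the best known rate from $d^2/n$ to $d^{3/2}/n$, and consistent estimation is possible exactly when $d=o(n)$. The optimal design perturbs randomly chosen neighborhoods and lets the perturbations collide, so that each is an invalid instrument. Products of independent mean-zero signs convert them into exactly valid moments. The lower bound applies to every design and every estimator. For $\beta=1$, the rate is $d/n$ up to a logarithmic factor.

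## 1 Introduction

Experiments in public health, economics and online platforms often involve units that influence one another. The usual target is the total treatment effect, which compares treating everyone with treating no one. No assignment reveals both states, so estimation depends on a model of interference and on a design suited to it (Aronow and Samii, 2017).

Existing methods fall into two groups. The first allows each outcome to depend arbitrarily on its neighborhood and uses units whose whole neighborhood receives the same treatment. It includes cluster randomization (Ugander et al., 2013; Ugander and Yin, 2023) and ego-cluster designs (Saint-Jacques et al., 2019). The conflict graph design of Kandiros et al. (2024) attains mean squared error $O(d^2/n)$ on every network of maximum degree $d$.

The second group restricts the outcomes to be additive (Yu et al., 2022) or to contain interactions of order at most $\beta$ (Cortez-Rodriguez et al., 2023). Under Bernoulli assignment, Cortez-Rodriguez et al. give an unbiased estimator with a variance bound of order $d^{\beta+2}/n$, and a lower bound that does not involve $d$. Eichhorn et al. (2024) combine this model with clustered designs, and Harshaw et al. (2022) construct unbiased weights for a given design in general linear models. Faster rates are available under additional structure, such as a low-rank random graph (Li and Wager, 2022).

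Two questions have remained unanswered. The first is whether low interaction order helps on a general network. To our knowledge, no design has improved on the rate $d^2/n$ there, although that rate needs no restriction on the order. The second is which rate is optimal when the design is free.

Our approach resembles an idea of Zhang et al. (2025) from Mendelian randomization. They show that one need not select valid instruments: products of independent, centered instruments yield valid moments even when every instrument is invalid. A similar choice arises in network experiments. A random perturbation of the neighborhood of a unit, which we call a *probe*, is an instrument for that unit's response. It becomes invalid when another probe overwrites part of it. The conflict graph design keeps only uncontaminated probes, which limits their number to about $n/d^2$ in the worst case. We use many more probes and remove the contamination with interaction moments.

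The paper makes three contributions.

First, we construct a design and an exactly unbiased estimator from colliding probes. Both can be computed in polynomial time on any network.

Second, we prove a lower bound over all designs and estimators that matches the risk of this estimator for every $2\le\beta\le d\le n$. Low order helps precisely when $\beta^2 d$ is small relative to $\min(d^2,n)$. The endpoint $\beta=d$ recovers the rate of Kandiros et al. (2024), and we do not claim that case as new.

Third, we show that additive interference is easier than pairwise interference, with rate $d/n$ up to a logarithm. For nonrandom bounded outcomes and fixed $\beta\ge2$, we show that our rate is optimal among all designs paired with estimators linear in the outcomes.

Section 2 gives the model and the construction, and Section 3 the lower bound. Section 4 defines the estimator, whose risk is analyzed in Section 5. Section 6 discusses what remains open. All proofs are in the Supplementary Material at the end.

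## 2 Constructive Identification

### 2.1 Data Structure and Notation

There are $n\ge2$ units. Unit $i$ has a known neighborhood $N_i\subseteq\{1,\dots,n\}$ containing $i$. The network has *degree at most $d$* if every $N_i$ has at most $d$ elements and every unit belongs to at most $d$ neighborhoods.

For an assignment $w\in\{0,1\}^n$ and a set $S$, write $w^S=\prod_{j\in S}w_j$, with $w^\emptyset=1$. Let $w^{(k)}$ be $w$ with its coordinates in $N_k$ set to zero. Define
$$\mathcal C_i=\{k\ne i:N_k\cap N_i\neq\emptyset\},\qquad \nu_i(S)=\#\{k\neq i:N_k\cap S\neq\emptyset\}\quad(S\subseteq N_i),$$
and
$$\Delta=\min(d^2,n),\qquad \Lambda=\min(2\Delta,\,72\beta^2d).$$
Then $|\mathcal C_i|\le\Delta$. The letters $c$ and $C$ denote positive universal constants.

### 2.2 The Low-Order Interaction Model

**Assumption 1 (Low-Order Interactions).** The potential outcomes satisfy
$$Y_i(w)=\sum_{S\subseteq N_i,\ |S|\le\beta}\theta_{iS}\,w^S .$$

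**Assumption 2 (Bounded Second Moments).** The coefficients $\theta_{iS}$ may be random, with arbitrary dependence, and $\mathbb E\{Y_i(w)^2\}\le1$ for every $i$ and $w$.

Assumption 1 is the model of Cortez-Rodriguez et al. (2023). When $\beta=d$, it allows arbitrary neighborhood interference. Assumption 2 covers nonrandom outcomes bounded by one, as well as random coefficients and correlated noise. The target is
$$\tau=\frac1n\sum_{i=1}^n\{Y_i(\mathbf 1)-Y_i(\mathbf 0)\}.$$

A *design* is a random element $U$, independent of the coefficients, which determines one assignment $W$. An *estimator* is any function of $U$ and the observed outcomes $Y_i=Y_i(W)$. The minimax risk is
$$R(n,d,\beta)=\max_{\text{network}}\ \inf_{\text{design},\ \hat\tau}\ \sup\ \mathbb E(\hat\tau-\tau)^2 .$$
The maximum is over networks of degree at most $d$, and the supremum is over coefficient distributions satisfying Assumptions 1 and 2. The design and the estimator may depend on the network.

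### 2.3 Identification via Constructed Interactions

Activate each unit independently with probability $q\le1/2$, and let $A_i$ be the activation indicator. An active unit $i$ requests a treatment pattern $Z_i\in\{0,1\}^{N_i}$, which is its probe. Competing requests are resolved in favor of control:
$$W_j=\begin{cases}Z_{ij},&\text{if $i$ is the only active unit with $j\in N_i$},\\ 0,&\text{if there is no such unit.}\end{cases}\tag{1}$$
Put $\lambda=-\log(1-q)$.

#### Example: Recovering a Single Pairwise Interaction

Suppose $Y_i(w)=\theta w_jw_{j'}$ and unit $i$ requests that all its neighbors be treated. The pair survives collisions with probability $(1-q)^{\nu}$, where $\nu=\nu_i(\{j,j'\})$. This probability varies across pairs, and the analyst does not know which pair matters. No single inverse probability weight removes the bias.

The required correction is $(1-q)^{-\nu}=\sum_h\lambda^h\nu^h/h!$. Suppose we could draw a random mask $V\in\{0,1\}^{N_i}$ and a mean-zero sign $\varepsilon$ such that $\mathbb E(\varepsilon V_jV_{j'})$ is proportional to $\nu$ for all pairs at once. Applying $h$ independent masks and multiplying their signs would then produce $\nu^h$. For $h\ge1$, this $h$-way interaction is orthogonal to the baseline outcome. The following lemma supplies such a mask.

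**Lemma 1 (Signed Masks).** For each $i$ there are a number $0\le a_i\le\Lambda$ and a random pair $(V,\varepsilon)\in\{0,1\}^{N_i}\times\{-1,1\}$ such that
$$a_i\,\mathbb E(\varepsilon V^S)=\nu_i(S)\qquad\text{for all }S\subseteq N_i,\ |S|\le2\beta .$$

Lemma 1 shows that the scale $a_i$ need only be of order $\beta^2d$, although a probe can have of order $d^2$ competitors.

Each unit now draws a probe $Z_i$ and a weight $\omega_i$, independently of the other units and of the activations.

- With probability $1/2$, set $Z_i=\mathbf 0$ and $\omega_i=-2$.
- Otherwise, draw $H\sim\mathrm{Poisson}(\lambda a_i)$ and independent copies $(V_h,\varepsilon_h)$ of the pair in Lemma 1. Set
$$Z_i=\prod_{h=1}^HV_h,\qquad \omega_i=2e^{\lambda a_i}\prod_{h=1}^H\varepsilon_h ,$$
where the first product is coordinatewise and empty products equal one.

The constructed instrument is $\xi_i=A_i\omega_i/q$.

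**Theorem 1 (Constructive Identification).** Under this design, $\mathbb E(\xi_i)=0$, and $\mathbb E(\xi_iW^S)=1$ for every nonempty $S\subseteq N_i$ with $|S|\le\beta$. Hence, under Assumption 1,
$$\mathbb E(\xi_iY_i\mid\theta)=Y_i(\mathbf 1)-Y_i(\mathbf 0).$$

Theorem 1 holds for every value of the coefficients and does not require any probe to escape collision.

The construction uses several known devices. Inverting a noise process with signed samples is the principle of probabilistic error cancellation (Temme et al., 2017). The randomized exponential series is the Poisson estimator (Beskos et al., 2006). Lemma 1 adapts the polynomial method for block sensitivity of Nisan and Szegedy (1994), and in particular the composition argument that Anshu et al. (2021) use for overlapping blocks.

## 3 Minimax Efficiency Theory

We next give the benchmark against which the construction is measured. Define
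$$\rho(n,d,\beta)=\frac{\Delta}{n}\min\Big\{1,\ \beta\sqrt{d/\Delta}\Big\}=\min\Big\{1,\ \frac{d^2}{n},\ \frac{\beta d^{3/2}}{n},\ \beta\sqrt{\frac dn}\Big\}.$$

**Theorem 2 (Minimax Lower Bound).** For all $1\le\beta\le d\le n$, we have $R(n,d,\beta)\ge d/(2n)$. If $\beta\ge2$, then also $R(n,d,\beta)\ge c\,\rho(n,d,\beta)$. Both bounds hold on undirected networks.

The second bound uses a network that resembles a two-sided market. Treatments are arranged in a grid, and each outcome depends on one row or one column. An accurate estimator must use the rows to reproduce the all-treated state and the columns to reproduce the all-control state. Consider the product of its row weights and column weights. Summed against the treatment matrix, this interaction must be near one if computed by rows and near zero if computed by columns. The proof measures the error needed to reconcile the two.

## 4 Estimation under Many Weak Moments

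### 4.1 Many Probes and Their Collisions

Each instrument $\xi_i$ is nonzero only with probability $q$, so it carries little information, and precision comes from averaging over all $n$ moments. Raising $q$ reduces the sampling variance, which is of order $1/(nq)$. It also increases collisions. Theorem 1 removes their bias, but one probe can disturb many others at once, which adds variance. The following consequence of Lemma 1 controls that effect. Here $\|\cdot\|$ denotes the $L^2$ norm over the random coefficients.

**Lemma 2 (Total Sensitivity).** Under Assumptions 1 and 2, for every $i$ and $w$,
$$\sum_{k\ne i}\|Y_i(w^{(k)})-Y_i(w)\|^2\le4\Lambda .$$

### 4.2 The Estimator

The proposed estimator is
$$\hat\tau=\frac1n\sum_{i=1}^n\xi_iY_i,\qquad\text{with}\qquad q=\frac1{2\sqrt{\Lambda\Delta}}.\tag{2}$$
Since $\lambda\le2q$, we have $\lambda a_i\le\sqrt{\Lambda/\Delta}\le\sqrt2$. Thus $|\omega_i|\le9$, and a probe uses at most $\sqrt2$ masks on average. The masks in the proof of Lemma 1 are explicit, so the design can be sampled in expected polynomial time.

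A probe has up to $q\Delta=\tfrac12\sqrt{\Delta/\Lambda}$ active competitors on average. This number diverges when $\beta^2d=o(\Delta)$. The design therefore operates in a regime where nearly every probe can be contaminated.

## 5 Theoretical Properties

### 5.1 Minimax Optimality

**Theorem 3 (Minimax Optimality).** Let $1\le\beta\le d\le n$. On every network of degree at most $d$, and under Assumptions 1 and 2, the estimator (2) is unbiased and satisfies
$$\mathbb E(\hat\tau-\tau)^2\le C\rho(n,d,\beta).$$
Consequently,
$$c\,\rho(n,d,\beta)\le R(n,d,\beta)\le C\rho(n,d,\beta)\qquad\text{for all }2\le\beta\le d\le n .$$
For any sequence with $1\le\beta\le d\le n$, we have $R(n,d,\beta)\to0$ if and only if $d\min(d,\beta^2)=o(n)$.

For fixed $\beta\ge2$, the rate is $d^{3/2}/n$ when $d\le\sqrt n$ and $\sqrt{d/n}$ when $d\ge\sqrt n$. The exponent of $d$ does not grow with the interaction order. Consistency extends from $d=o(\sqrt n)$, the range covered by the rate $d^2/n$, to $d=o(n)$. When $d\le\sqrt n$, the risk grows linearly in $\beta$ until $\beta$ is of order $\sqrt d$. Beyond that point, the model is as hard as arbitrary neighborhood interference.

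### 5.2 Additive Interference

For $\beta=1$, probes can be added together without overwriting one another. Draw independent uniform signs $\sigma_i$, and put $X_j=\sum_{k:j\in N_k}\sigma_k$ and $L=\sqrt{6d\log n}$. Given the signs, treat units independently, with
$$\mathbb E(2W_j-1\mid\sigma)=\max\{-1,\min(1,X_j/L)\}.$$

**Theorem 4 (Additive Interference).** For $\beta=1$, the estimator $\tilde\tau=(2L/n)\sum_i\sigma_iY_i$ has mean squared error at most $Cd\log n/n$. Hence
$$d/(2n)\le R(n,d,1)\le Cd\log n/n .$$

The degree exponent thus rises from $1$ to $3/2$ as soon as pairwise interactions are allowed.

### 5.3 Nonrandom Potential Outcomes

Cortez-Rodriguez et al. (2023) treat the coefficients as nonrandom and bound $\sum_S|\theta_{iS}|$. Our upper bounds apply directly to that class. Call an estimator *linear* if it is an affine function of the observed outcomes, with coefficients that may depend arbitrarily on $U$. Horvitz–Thompson, Hájek and least squares estimators are all linear.

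**Theorem 5 (Nonrandom Outcomes).** Restrict to nonrandom coefficients with $\sum_S|\theta_{iS}|\le1$ for every $i$. For $2\le\beta\le d\le n$, the minimax risk over all designs and all linear estimators, on the worst network, lies between
$$c\min\{d^{3/2}/n,\sqrt{d/n}\}\qquad\text{and}\qquad C\beta\min\{d^{3/2}/n,\sqrt{d/n}\}.$$
Over all estimators it is at least $cd/n$, for every $\beta\ge1$. For fixed $\beta$, uniformly consistent estimation is therefore possible if and only if $d=o(n)$.

## 6 Discussion

This paper determines the minimax rate for the total treatment effect under low-order network interference, with the design and the estimator both unrestricted. The construction parallels the principle of Zhang et al. (2025), here with instruments that the experimenter generates: contaminated instruments are kept, and interactions of independent variables restore valid moments.

Three questions are not settled here. First, for nonrandom bounded outcomes, the matching lower bound covers linear estimators only. In that class, with fixed $\beta\ge2$ and $d\le\sqrt n$, the risk of the best nonlinear estimator is known only to lie between the orders $d/n$ and $d^{3/2}/n$. Second, the additive case retains a logarithmic gap. Third, our rates concern the worst network of a given degree, and particular networks can permit faster rates.

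## Supplementary Material

### S1 Proof of Lemma 1

If $\mathcal C_i$ is empty, take $a_i=0$. Otherwise we give two constructions and use the one with the smaller $a_i$.

*First construction.* With probability $1/2$, take $V=\mathbf 1$ and $\varepsilon=1$. Otherwise choose $k$ uniformly from $\mathcal C_i$, and take $V=\mathbf 1^{(k)}$ and $\varepsilon=-1$. Then $\mathbb E(\varepsilon V^S)=\nu_i(S)/(2|\mathcal C_i|)$, so $a_i=2|\mathcal C_i|\le2\Delta$ works.

*Second construction.* Let $T_s$ be the Chebyshev polynomial of degree $s=\lceil\pi\sqrt d/2\rceil\le3\sqrt d$, and put
$$P(t)=\tfrac12\big[1+T_s\big(1-t\{1-\cos(\pi/s)\}\big)\big].$$
Since $1-\cos(\pi/s)\le\pi^2/(2s^2)\le2/d$, we have $0\le P\le1$ on $[0,d]$. Also $P(0)=1$ and $P(1)=0$.

For $u\in[0,1]$, draw independent Bernoulli$(u)$ variables $B_k$, $k\in\mathcal C_i$. Given these, draw the coordinates $V_j$ independently as Bernoulli variables with means $P(\sum_{k\in\mathcal C_i:\,j\in N_k}B_k)$. Then
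$$g_S(u):=\mathbb E_u(V^S)=\mathbb E_u\prod_{j\in S}P\Big(\sum_{k\in\mathcal C_i:\,j\in N_k}B_k\Big).$$
The product is a polynomial of degree at most $s|S|$ in the $B_k$. Hence $g_S$ is a polynomial in $u$ of degree at most $D=2\beta s$. The product equals one when all $B_k$ vanish. When only $B_k$ equals one, it is zero if $N_k$ meets $S$ and one otherwise. Therefore $g_S'(0)=-\nu_i(S)$.

Let $u_l=\{1-\cos(l\pi/D)\}/2$ for $l=0,\dots,D$. Let $\gamma_l$ be the derivative at zero of the $l$th Lagrange basis polynomial for these nodes. Every polynomial $g$ of degree at most $D$ satisfies $g'(0)=\sum_l\gamma_lg(u_l)$. Because $0=u_0<\dots<u_D$, the sign of $\gamma_l$ is $(-1)^{l+1}$. The polynomial $g(u)=T_D(1-2u)$ has $g(u_l)=(-1)^l$ and $g'(0)=-2D^2$, which gives $\sum_l|\gamma_l|=2D^2$.

Set $a_i=2D^2\le72\beta^2d$. Choose $l$ with probability $|\gamma_l|/a_i$, put $\varepsilon=(-1)^l$, and draw $V$ with $u=u_l$. Then
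$$a_i\,\mathbb E(\varepsilon V^S)=-\sum_l\gamma_lg_S(u_l)=\nu_i(S).\qquad\blacksquare$$

### S2 Proof of Theorem 1

Fix $S\subseteq N_i$ with $|S|\le\beta$, and write $\nu=\nu_i(S)$. In the second branch of the probe distribution, independence of the masks and Lemma 1 give
$$\mathbb E(\omega_iZ_i^S)=2e^{\lambda a_i}\,\mathbb E\{(\nu/a_i)^H\}=2e^{\lambda\nu}=2(1-q)^{-\nu}.$$
If $a_i=0$, then $H=\nu=0$ and the conclusion is the same. The first branch has $\omega_iZ_i^S=-2\cdot1\{S=\emptyset\}$. Averaging the two branches,
$$\mathbb E(\omega_iZ_i^S)=(1-q)^{-\nu}-1\{S=\emptyset\}.$$

On the event $A_i=1$, rule (1) gives
$$W^S=Z_i^S\prod_{k\ne i:\,N_k\cap S\neq\emptyset}(1-A_k).$$
The product is independent of $(A_i,Z_i,\omega_i)$ and has mean $(1-q)^\nu$. Since $\nu_i(\emptyset)=0$, it follows that $\mathbb E(\xi_iW^S)=1\{S\neq\emptyset\}$. Finally,
$$\mathbb E(\xi_iY_i\mid\theta)=\sum_{S\ne\emptyset}\theta_{iS}=Y_i(\mathbf 1)-Y_i(\mathbf 0).\qquad\blacksquare$$

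### S3 Proof of Theorem 2

We bound the minimax risk from below by Bayes risks. In both constructions, unused units are isolated and have zero outcomes.

*Step 1: the bound $d/(2n)$.* Take $\lfloor n/d\rfloor\ge n/(2d)$ disjoint stars, each with $d$ units. In a star with center $j$, give all units the outcome $\alpha_1w_j+\alpha_0(1-w_j)$. Let all the $\alpha$'s be independent uniform signs. Each star contributes $(d/n)(\alpha_1-\alpha_0)$ to $\tau$, and under any assignment one of its two signs is unobserved. The posterior variance of $\tau$ is therefore $\lfloor n/d\rfloor(d/n)^2\ge d/(2n)$.

Now let $\beta\ge2$, and put $K=\Delta/d=\min(d,n/d)$. Then $\rho=(\Delta/n)\min(1,\beta/\sqrt K)$. If $K<8$, then $\rho\le8d/n$ and Step 1 suffices. Assume $K\ge8$.

*Step 2: the network.* Let $k=\lfloor K/4\rfloor$ and $m=\lfloor d/4\rfloor$, so that $k\le m$ and $km\ge\Delta/64$. A *block* contains $k^2$ cell units, indexed by $(x,y)\in\{1,\dots,k\}^2$. It also contains $m$ units for each row and $m$ units for each column, each adjacent to all cells of its row or column.

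Neighborhoods have size $k+1$ or $2m+1$, and both are at most $d$. A block has at most $3km\le n$ units. We can thus fit $J=\lfloor n/(3km)\rfloor\ge n/(6km)$ disjoint blocks.

*Step 3: the prior.* Put $r=\beta-1$, and define
$$p(h)=\frac{\sin(2r\vartheta)\cos\vartheta}{2r\sin\vartheta},\qquad h=\sin^2\vartheta\in[0,1].$$
Equivalently, $p(h)=(1-h)\,\mathsf U_{r-1}(1-2h)/r$, where $\mathsf U_{r-1}$ is the Chebyshev polynomial of the second kind. So $p$ is a polynomial of degree $r$, and
$$p(0)=1,\qquad p(1)=0,\qquad |p(h)|\le1,\qquad 4r^2h\,p(h)^2\le1.\tag{3}$$

Let $h_x$ be the fraction of untreated cells in row $x$, and $h'_y$ the fraction of treated cells in column $y$. Define
$$F_x(w)=b_x+p(h_x)\Big\{\alpha+\frac{2r}{\sqrt k}\sum_y\eta_y(1-w_{xy})\Big\},$$
$$F'_y(w)=b'_y-p(h'_y)\Big\{\alpha'+\frac{2r}{\sqrt k}\sum_x\eta'_xw_{xy}\Big\}.\tag{4}$$
All of $b_x,b'_y,\alpha,\alpha',\eta_y,\eta'_x$ are independent standard normal variables, drawn independently for each block. Units of row $x$ have outcome $F_x/\sqrt3$, units of column $y$ have outcome $F'_y/\sqrt3$, and cells have outcome zero.

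These polynomials have degree at most $\beta$. By (3),
$$\mathbb E F_x(w)^2=1+p(h_x)^2+4r^2h_x\,p(h_x)^2\le3,$$
and likewise for $F'_y$. Assumptions 1 and 2 therefore hold. Moreover, $F_x(\mathbf 1)-F_x(\mathbf 0)=\alpha$ and $F'_y(\mathbf 1)-F'_y(\mathbf 0)=\alpha'$. Hence
$$\tau=\frac{km}{\sqrt3\,n}\sum_{\text{blocks}}(\alpha+\alpha').$$

*Step 4: an inequality valid for every assignment.* Condition on $U$, and write $w$ for the resulting assignment. The data and the parameters are then jointly Gaussian. In one block, the posterior variances $E$ of $\alpha$ and $E'$ of $\alpha'$ equal the errors of their best linear predictors, say $\sum_xt_xF_x$ and $\sum_yt'_yF'_y$. Put $f_x=t_xp(h_x)$ and $g_y=-t'_yp(h'_y)$. Using $|p|\le1$,
$$E\ge\sum_xf_x^2+\Big(\sum_xf_x-1\Big)^2+\frac{4r^2}{k}\sum_y\Big\{\sum_xf_x(1-w_{xy})\Big\}^2,$$
$$E'\ge\sum_yg_y^2+\Big(\sum_yg_y-1\Big)^2+\frac{4r^2}{k}\sum_x\Big\{\sum_yg_yw_{xy}\Big\}^2 .$$

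Suppose $E\le1/4$ and $E'\le1/4$. Then $\sum_xf_x\ge1/2$ and $\sum_yg_y\ge1/2$. Write $1=(1-w_{xy})+w_{xy}$ and apply the Cauchy–Schwarz inequality to each part:
$$\frac14\le\sum_{x,y}f_xg_y=\sum_yg_y\sum_xf_x(1-w_{xy})+\sum_xf_x\sum_yg_yw_{xy}\le\frac{\sqrt k}{r}\sqrt{EE'}\le\frac{\sqrt k}{2r}(E+E').$$
In all cases, therefore, $E+E'\ge\min\{1/4,\ r/(2\sqrt k)\}$.

*Step 5: summing over blocks.* Given $U$, the row and column systems of all blocks are independent, so their posterior variances add. This is true for any design, including one that correlates treatments across blocks. Since $r\ge\beta/2$ and $k\le K$, the Bayes risk is at least
$$\frac{(km)^2}{3n^2}\,J\,\min\Big\{\frac14,\frac r{2\sqrt k}\Big\}\ge\frac{km}{72n}\min\Big\{1,\frac{\beta}{\sqrt K}\Big\}\ge\frac{\rho}{4608}.\qquad\blacksquare$$

### S4 Proof of Lemma 2

Every function $F$ of degree at most $2\beta$ on $\{0,1\}^{N_i}$ satisfies
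$$\sum_{k\ne i}\{F(w)-F(w^{(k)})\}=a_i\,\mathbb E\{\varepsilon F(wV)\},$$
where $wV$ is the coordinatewise product. Indeed, for $F(w)=w^S$, both sides equal $\nu_i(S)w^S$ by Lemma 1.

Fix $w$ and take $F(v)=\|Y_i(v)-Y_i(w)\|^2$. This function has degree at most $2\beta$, vanishes at $w$, and lies in $[0,4]$. Hence $\sum_{k\ne i}F(w^{(k)})\le4a_i\le4\Lambda$. $\blacksquare$

### S5 Proof of Theorem 3

Let $Q=\sum_i\xi_iY_i(W)$. Given the coefficients, $Q$ is a function of the independent triples $U_k=(A_k,Z_k,\omega_k)$, and its mean is $n\tau$ by Theorem 1.

We use the Efron–Stein inequality in the following form (Boucheron et al., 2013, Theorem 3.1). If $Q$ is a square-integrable function of independent variables $U_k$, and $Q_k$ does not depend on $U_k$, then $\operatorname{Var}(Q)\le\sum_k\mathbb E(Q-Q_k)^2$.

Let $Q_k^-$ and $Q_k^+$ be the values of $Q$ with $A_k$ set to zero and to one. Apply the inequality with $Q_k=Q_k^-$, and then average over the coefficients:
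$$n^2\,\mathbb E(\hat\tau-\tau)^2\le q\sum_k\mathbb E\|Q_k^+-Q_k^-\|^2=\frac q{1-q}\sum_k\mathbb E\big\{(1-A_k)\|Q_k^+-Q\|^2\big\}.\tag{5}$$

Suppose $A_k=0$, and consider activating $k$. For each active unit $i$, this sets the coordinates in $N_i\cap N_k$ to zero and leaves the rest of $N_i$ unchanged. Writing $W^+$ for the new assignment,
$$Q_k^+-Q=\frac{\omega_k}{q}Y_k(W^+)+\sum_{i\in\mathcal C_k}\xi_iD_{ik},\qquad D_{ik}=Y_i(W^{(k)})-Y_i(W).$$
The first term has norm at most $9/q$. Let $M_k=\sum_{l\in\mathcal C_k}A_l$. By the Cauchy–Schwarz inequality, the squared norm of the second term is at most $81q^{-2}M_k\sum_{i\in\mathcal C_k}A_i\|D_{ik}\|^2$. Substituting in (5) and using $q\le1/2$,
$$n^2\,\mathbb E(\hat\tau-\tau)^2\le\frac{162n}{q}+\frac{324}{q}\sum_i\sum_{k\in\mathcal C_i}\mathbb E\big(A_iM_k\|D_{ik}\|^2\big).\tag{6}$$

To separate $M_k$ from $D_{ik}$, note that
$$M_k\le1+M_i+M_{k\setminus i},\qquad M_{k\setminus i}=\sum_{l\in\mathcal C_k\setminus(\mathcal C_i\cup\{i\})}A_l .$$
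The restriction of $W$ to $N_i$ depends only on the $U_l$ with $l\in\mathcal C_i\cup\{i\}$. Thus $M_{k\setminus i}$ is independent of $A_i\|D_{ik}\|^2$, and its mean is at most $q\Delta$. Lemma 2 holds for every realization of $W$, and $M_i$ is independent of $A_i$. Therefore
$$\sum_{k\in\mathcal C_i}\mathbb E\big(A_iM_k\|D_{ik}\|^2\big)\le\mathbb E\Big\{A_i(1+M_i+q\Delta)\sum_{k\in\mathcal C_i}\|D_{ik}\|^2\Big\}\le4\Lambda q(1+2q\Delta).$$

Insert this in (6), and use $q=1/(2\sqrt{\Lambda\Delta})$ and $\Lambda\le2\Delta$:
$$\mathbb E(\hat\tau-\tau)^2\le\frac1n\Big\{\frac{162}{q}+1296\,\Lambda(1+2q\Delta)\Big\}\le\frac{3500\sqrt{\Lambda\Delta}}{n}\le C\rho .$$
Together with Theorem 2, this gives the two-sided bound.

For the last claim, put $x=d^2/n$ and $y=\beta^2d/n$. Then $\rho=\min(1,x,\sqrt{xy},\sqrt y)$, which tends to zero exactly when $\min(x,y)$ does. This proves the claim for $\beta\ge2$. For $\beta=1$, use $d/(2n)\le R(n,d,1)\le C\sqrt{d/n}$. $\blacksquare$

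### S6 Proof of Theorem 4

Write $Y_i(w)=b_i+\sum_{j\in N_i}\phi_{ij}(2w_j-1)$, so that $\tau=(2/n)\sum_{i,j}\phi_{ij}$. Averaging Assumption 2 over $w$ gives $\|b_i\|^2+\sum_j\|\phi_{ij}\|^2\le1$. By convexity and symmetry, $\|\sum_j\phi_{ij}z_j\|\le1$ whenever all $|z_j|\le1$.

Put
$$G_{ik}=\sum_{j\in N_i\cap N_k}\phi_{ij}=\tfrac12\{Y_i(\mathbf 1)-Y_i(\mathbf 1^{(k)})\}.$$
Lemma 2 gives $\sum_{k\ne i}\|G_{ik}\|^2\le72d$.

Decompose $2W_j-1=X_j/L+e_j+\zeta_j$. Here $e_j$ is the truncation error in the conditional mean, and the $\zeta_j$ are independent and centered given $\sigma$, with variances at most one. Since $\sum_iG_{ii}=n\tau/2$,
$$\frac{n}{2L}(\tilde\tau-\tau)=\sum_i\sigma_ib_i+\frac1L\sum_{i\ne k}\sigma_i\sigma_kG_{ik}+\sum_j\zeta_j\sum_{i:j\in N_i}\sigma_i\phi_{ij}+\sum_i\sigma_i\sum_{j\in N_i}\phi_{ij}e_j .$$

By orthogonality, the first three terms have second moments at most $n$, $144nd/L^2$ and $n$, respectively. The last term has norm at most $n\max_j|e_j|$, where $|e_j|\le(d/L)\,1\{|X_j|>L\}$. Hoeffding's inequality gives $\Pr(|X_j|>L)\le2n^{-3}$, so this term has second moment at most $2d^2/L^2\le n$.

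All four second moments are at most $Cn$, so $\mathbb E(\tilde\tau-\tau)^2\le CL^2/n$. The lower bound is in Theorem 2. $\blacksquare$

### S7 Proof of Theorem 5

The class satisfies Assumption 2, and the estimator (2) is linear. The upper bound thus follows from Theorem 3, because $\rho(n,d,\beta)\le\beta\min\{d^{3/2}/n,\sqrt{d/n}\}$.

After division by three, the prior in Step 1 of Section S3 is supported on the class. This gives the bound $cd/n$ for all estimators. It also gives the bound for linear estimators when $K<8$.

For $K\ge8$, use (4) with $r=1$, so that $p(h)=1-h$. Replace the variables $b_x,b'_y,\alpha,\alpha'$ by independent uniform signs. Replace each of the vectors $\eta$ and $\eta'$ by $\sqrt k$ times an independent, uniformly chosen signed coordinate vector. The first two moments of the coefficients are unchanged. Every realization of $F_x$ or $F'_y$ now has degree at most two and absolute coefficient sum at most seven. After rescaling, this prior is supported on the class.

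Given $U$, the mean squared error of a linear estimator depends on the prior only through its first two moments. Up to the rescaling, it therefore equals the error under the Gaussian prior, which is at least $c\,\rho(n,d,2)$ by Section S3. Finally, $\rho(n,d,2)\ge\min\{d^{3/2}/n,\sqrt{d/n}\}$. $\blacksquare$

## References

Anshu, A., Ben-David, S. and Kundu, S. (2021). On query-to-communication lifting for adversary bounds. *Computational Complexity Conference*.

Aronow, P. M. and Samii, C. (2017). Estimating average causal effects under general interference, with application to a social network experiment. *Annals of Applied Statistics* 11, 1912–1947.

Beskos, A., Papaspiliopoulos, O., Roberts, G. O. and Fearnhead, P. (2006). Exact and computationally efficient likelihood-based estimation for discretely observed diffusion processes. *Journal of the Royal Statistical Society B* 68, 333–382.

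Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford University Press.

Cortez-Rodriguez, M., Eichhorn, M. and Yu, C. L. (2023). Exploiting neighborhood interference with low-order interactions under unit randomized design. *Journal of Causal Inference* 11.

Eichhorn, M., Khan, S., Ugander, J. and Yu, C. L. (2024). Low-order outcomes and clustered designs: combining design and analysis for causal inference under network interference. arXiv:2405.07979.

Harshaw, C., Sävje, F. and Wang, Y. (2022). A design-based Riesz representation framework for randomized experiments. arXiv:2210.08698.

Kandiros, V., Pipis, C., Daskalakis, C. and Harshaw, C. (2024). The conflict graph design: estimating causal effects under arbitrary neighborhood interference. arXiv:2411.10908.

Li, S. and Wager, S. (2022). Random graph asymptotics for treatment effect estimation under network interference. *Annals of Statistics* 50, 2334–2358.

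Nisan, N. and Szegedy, M. (1994). On the degree of Boolean functions as real polynomials. *Computational Complexity* 4, 301–313.

Saint-Jacques, G., Varshney, M., Simpson, J. and Xu, Y. (2019). Using ego-clusters to measure network effects at LinkedIn. arXiv:1903.08755.

Temme, K., Bravyi, S. and Gambetta, J. M. (2017). Error mitigation for short-depth quantum circuits. *Physical Review Letters* 119, 180509.

Ugander, J., Karrer, B., Backstrom, L. and Kleinberg, J. (2013). Graph cluster randomization: network exposure to multiple universes. *Proceedings of KDD*.

Ugander, J. and Yin, H. (2023). Randomized graph cluster randomization. *Journal of Causal Inference* 11.

Yu, C. L., Airoldi, E. M., Borgs, C. and Chayes, J. T. (2022). Estimating the total treatment effect in randomized experiments with unknown network structure. *Proceedings of the National Academy of Sciences* 119.

Zhang, D., Yao, M., Liu, Z. and Sun, B. (2025). Constructive instrumental variable identification and inference with many weak interaction moments. arXiv:2504.13565.
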